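\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{mainA}{Theorem A (Finiteness Theorem)}
\newtheorem*{mainB}{Theorem B (Symmetry)}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hZ}{\hat{Z}}

\title{A Short Proof of the Finiteness Theorem for Positive
Quaternionic-K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of LeBrun's theorem that each dimension contains only
finitely many homothety classes of compact quaternionic-K\"ahler manifolds of
positive scalar curvature. The proof builds geodesic symmetries directly from
deformations of a twistor fiber, so it also recovers the recent result that these
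manifolds are symmetric. It needs no classification or boundedness theorem for
Fano manifolds, and no uniqueness theorem for K\"ahler-Einstein metrics.
\end{abstract}

Parallel transport around loops attaches to each connected Riemannian manifold
its {\em holonomy group}. A manifold of dimension $4n\geq 8$ is
{\em quaternionic-K\"ahler} when this group lies in $Sp(n)\cdot Sp(1)$, one of the
entries in Berger's list. Its metric is then Einstein \cite{besse}, and we call
the manifold {\em positive} if it is compact and has positive scalar curvature.
The symmetric examples were listed by Wolf \cite{wo}. In 1993, LeBrun
\cite{L,ls} proved the following.

\begin{mainA}
For each $n\geq 1$, the positive quaternionic-K\"ahler manifolds of dimension
$4n$ fall into finitely many classes under isometry and rescaling.
\end{mainA}

His proof applies Mori theory and Nadel's boundedness theorem to the twistor
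space. It then combines the rigidity of contact structures with a stratification
of the Chow variety, and recovers the metric by the Bando-Mabuchi theorem.
In 2026, preprints of OpenAI \cite{oai} and of Hu, Liu and Wan \cite{hlw} gave
proofs of a stronger statement, the LeBrun-Salamon conjecture:

\begin{mainB}
Every positive quaternionic-K\"ahler manifold is a symmetric space.
\end{mainB}

Fu \cite{fu} has since given a simplified account; see also \cite{hlw2,ye}.
The proofs in \cite{oai,hlw,fu} first reduce to Picard number one, using the
classification of projective contact manifolds in \cite{kpsw}. They then draw on
the structure theory of minimal rational curves and identify the twistor space
with an adjoint variety. The metric must still be recovered from that variety.

We shall reach Theorem B, and hence Theorem A, without any of these steps. Fix a
point $x$ of the twistor space. Only finitely many deformations of the twistor
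fiber join $x$ to a general point, and the contact form assigns a number $a$ to
each. We show that $a^2$ is single-valued. It is then the Hamiltonian of a vector
field with a double zero at $x$, and this field produces a geodesic symmetry.

Several ideas here are borrowed. The function $a^2$ is the two-point section of
\cite{oai} with one point held fixed, and is also the contact Hamiltonian of
\cite{hlw}. Both papers prove the cancellation at a node which appears below as
Lemma \ref{bound}. Proving single-valuedness by restricting to lines is the
method of \cite{oai}. Fu relates that method to work of Hwang and Mok, and traces
the study of conics through two points to Wi\'sniewski \cite{wis}. We prove
everything that we use from these sources.

Two steps appear to be new, and they account for the simplification.
\begin{itemize}
\item In Proposition \ref{single} we test $a^2$ on the two halves of a broken
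twistor fiber. If no broken fiber has two movable halves, we test $a$ on an
unbroken one. This replaces both the Picard reduction and the structure theory of
minimal rational curves.
\item In Proposition \ref{sym} we pass from one vector field to a geodesic
symmetry by linear algebra. This replaces the proof of homogeneity, the
identification of the twistor space, and the recovery of the metric.
\end{itemize}
The results we quote are the twistor construction, basic deformation theory and
stable reduction for rational curves, and Cartan's theory of symmetric spaces.

\section{Preliminaries}

As in \cite{L}, a $4$-manifold counts as quaternionic-K\"ahler if it is Einstein
and half-conformally flat. Throughout, $(M^{4n},g)$ is positive and $n\geq 1$.
Let $Q\subset\mathrm{End}\,TM$ be the parallel bundle of imaginary quaternions.
The skew endomorphisms of $T_mM$ which normalize $Q_m$ form the direct sum
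$\mathfrak{sp}(n)\oplus Q_m$, where $\mathfrak{sp}(n)$ consists of those which
commute with $Q_m$.

\begin{thm}[Salamon \cite{S}, B\'erard-Bergery; see \cite{besse}, Chapters 13
and 14]\label{tw}
The {\em twistor space} $Z=\{J\in Q: J^2=-1\}$, with projection $\wp:Z\to M$, is
a simply connected complex projective manifold of dimension $2n+1$. Moreover:
\begin{itemize}
\item each fiber of $\wp$ is a holomorphic $\CP_1$ with normal bundle
$\cO(1)^{\oplus 2n}$;
\item the horizontal distribution $D$ is a holomorphic contact structure, and
$\wp_*$ identifies $D_J$ with the complex vector space $(T_{\wp(J)}M,J)$;
\item the map $\sigma:J\mapsto -J$ is anti-holomorphic and preserves $D$;
\item the line bundle $L=TZ/D$, with the Hermitian metric given by the round
fibers, is positive, and its curvature defines a K\"ahler metric for which $\wp$
is a Riemannian submersion onto a constant multiple of $g$.
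\end{itemize}
\end{thm}

In particular, $M$ is simply connected and $L$ is ample. For any fiber $C$,
\begin{equation}\label{split}
L\cdot C=2,\qquad TZ|_C\otimes\cO(-1)\cong\cO(1)\oplus\cO^{\oplus 2n}.
\end{equation}
A {\em contact field} is a holomorphic vector field on $Z$ whose flow preserves
$D$. We identify the holomorphic and real tangent bundles of $Z$. The next fact
is well known \cite{S,nt}, and we recall its proof.

\begin{lem}\label{kill}
Every contact field has the form $\tilde K_1+i\tilde K_2$, where $\tilde K_j$ is
the natural lift of a Killing field $K_j$ of $M$ which preserves $Q$.
\end{lem}

\begin{proof}
Since $\sigma$ acts on contact fields as an anti-linear involution, it suffices
to show that a $\sigma$-invariant one is such a lift. By a dimension count, the
holomorphic sections of the normal bundle of $\wp^{-1}(m)$ are the maps
$J\mapsto v_1+Jv_2$ with $v_j\in T_mM$. The invariant ones have $v_2=0$, so our
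field projects to a vector field $K$ on $M$. Its flow maps fibers to fibers by
M\"obius maps which commute with $\sigma$, that is, by isometries. The flow thus
preserves the metric of $L$ and its curvature, so $K$ is Killing. Being
complex-linear on $D$, the flow is the natural lift of that of $K$.
\end{proof}

\begin{defn}
A holomorphic map $f:\CP_1\to Z$ is a {\em line} if $f^*L$ has degree $1$, and a
{\em conic} if $f^*L$ has degree $2$. It is {\em free} if $f^*TZ$ is generated by
global sections. A {\em broken conic} is a pair of intersecting lines whose
homology classes add up to $[C]$.
\end{defn}

We use three standard facts about deformations \cite[II.3]{ko}.
\begin{description}
\item[(F1)] A free curve can be deformed so as to miss a given subvariety of
codimension at least $2$, and to meet a given hypersurface transversely at smooth
points.
\item[(F2)] There is a proper closed subvariety $N\subset Z$ which contains every
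non-free line. We fix one.
\item[(F3)] $Y\cdot C>0$ for every irreducible hypersurface $Y\subset Z$.
\end{description}
The first two come from Sard's theorem applied to evaluation maps. For the third,
take the fiber through a point of $Y$. By (\ref{split}), its deformations through
that point fill an open set, so one of them meets $Y$ without lying in $Y$.

\section{Lines and Conics}

Let $\varpi:\hZ\to Z$ be the complement of the zero section in
$L^*\subset T^*Z$, and let $\alpha$ be its tautological $1$-form. The contact
condition says that $\omega=d\alpha$ is symplectic. For any map $G$ into $\hZ$
and any nowhere zero function $\phi$, we have
\begin{equation}\label{hom}
(\phi G)^*\alpha=\phi\, G^*\alpha .
\end{equation}
A section $\eta$ of $L$ is the same thing as a function on $\hZ$ which is
homogeneous of degree $1$. Its Hamiltonian field $X$, defined by
$\omega(X,\cdot)=d\eta$, is $\C^*$-invariant and projects to a contact field.

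A map $\CP_1\to Z$ of degree $k$ lifts to a map $F:\C^2-0\to\hZ$ which is
homogeneous of degree $k$ in the coordinates $(u,v)$. The lift is unique once
$F(1,0)$ is chosen, and we also call it a line or conic when $k=1$ or $2$.
The form $F^*\alpha$ is a section of $\Omega^1_{\CP_1}(k)$. It therefore vanishes
for a line, while for a conic
$$F^*\alpha=a(F)\,(u\,dv-v\,du),\qquad a(F)\in\C .$$
A twistor fiber has $a\neq 0$, being transverse to $D$. For a conic we also set
$$V(F)=\frac{\partial F}{\partial u}(0,1)\in T_{F(0,1)}\hZ .$$

Our first lemma is familiar from the study of contact lines; cf.\ \cite{keb}.

\begin{lem}\label{lines}
Let $\Lambda_z$ be the Zariski closure of the union of $\{z\}$ and all lines
through $z\in Z$. Each irreducible component of $\Lambda_z$ contains $z$ and has
dimension at most $n$. In particular, $\Lambda_z$ has codimension at least $2$.
\end{lem}

\begin{proof}
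Fix $\hat z$ over $z$. The lines sending $(1,0)$ to $\hat z$ form finitely many
algebraic families $G:T\times(\C^2-0)\to\hZ$ with $T$ smooth and connected. Each
sweeps out an irreducible subset of $Z$ containing $z$. By homogeneity,
$G^*\alpha=u\beta_0+v\beta_1$ for $1$-forms $\beta_j$ on $T$. Thus, for $\tau$
tangent to $T$,
$$\beta_0(\tau)=\omega(G_u,G_*\tau),\qquad \beta_1(\tau)=\omega(G_v,G_*\tau).$$
At $(u,v)=(1,0)$ we have $G_*\tau=0$, so $G^*\alpha=0$. The swept set is
therefore tangent to $D$ at its general point, and so has dimension at most $n$.
\end{proof}

\begin{lem}\label{var}
Let $F_t$ be a holomorphic family of conics with $F_t(1,0)$ constant. If a dot
denotes $\partial/\partial t$, then $2\dot a=\omega(V,\dot F(0,1))$.
\end{lem}

\begin{proof}
In the variables $(t,u,v)$, homogeneity gives
$$F^*\alpha=a\,(u\,dv-v\,du)+(b_0u^2+b_1uv+b_2v^2)\,dt,$$
where $a$ and the $b_j$ depend only on $t$. Taking the exterior derivative, we find
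$$\omega(F_v,\dot F)|_{(1,0)}=b_1-\dot a,\qquad
\omega(F_u,\dot F)|_{(0,1)}=b_1+\dot a .$$
The first of these vanishes by hypothesis, so the second is $2\dot a$.
\end{proof}

\begin{lem}\label{bound}
Let $F_t$ be an algebraic family of conics homologous to $C$, defined for
$t\neq 0$ near a point $t=0$ of a smooth curve. Suppose that $F_t(1,0)$ and
$F_t(0,1)$ converge in $\hZ$ as $t\to 0$, to points over $x$ and $y$, and that
$y\notin\Lambda_x$. Then $a$ and $aV$ stay bounded. If no broken conic contains
both $x$ and $y$, then $V$ stays bounded too.
\end{lem}

\begin{proof}
Mark the points $[1:0]$ and $[0:1]$, and apply stable reduction
\cite[\S 4.2]{fp}. After a finite base change, our curves extend to a flat family
$S$ over a disk, with a map $\Phi:S\to Z$. The central fiber $S_0$ is a nodal
tree of rational curves, the marks are distinct smooth points of it, and each
component contracted by $\Phi$ carries at least three nodes or marks.

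Since $L$ is ample and has total degree $2$, at most two components are
uncontracted. A maximal contracted subtree would thus either carry both marks,
or carry one mark and join two lines. Either way $y\in\Lambda_x$, so nothing is
contracted. Nor can both marks lie on one line. Hence $S_0$ is either
irreducible, or a broken conic with one mark on each line.

It suffices to prove the bounds for any conics $G_t$ which represent the same
marked curves and for which $G_t(1,0)$ and $G_t(0,1)$ converge in $\hZ$. Indeed,
we then have $F_t(u,v)=G_t(\lambda_tu,\mu_tv)$, where $\lambda_t^2$ and $\mu_t^2$
have finite non-zero limits. If $S_0$ is irreducible, we can take $G_t$
holomorphic across $t=0$, and all the bounds follow.

Otherwise, add one more section through each component of $S_0$. This makes $S$ a
pull-back of the universal stable $4$-pointed rational curve. After a further
base change, its fibers are therefore
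$$S_t=\{p_1q_1=\delta^2p_0q_0\}\subset\CP_1\times\CP_1,$$
with marks $([0:1],[1:0])$ and $([1:0],[0:1])$. Here $\delta=\delta(t)$ is
holomorphic and vanishes only at $t=0$. The bundles $\Phi^*L$ and $\cO(1,1)$ have
the same degree on each component of each fiber. As the fibers have genus $0$,
these bundles are isomorphic over a smaller disk. So $\Phi$ lifts to a
holomorphic map $\hat\Phi_t(p_0,p_1;q_0,q_1)$ into $\hZ$, homogeneous of degree
$1$ in $p$ and in $q$. Put
$$G_t(u,v)=\delta^{-1}\hat\Phi_t(v,\delta u;\,u,\delta v).$$
Then $G_t(1,0)=\hat\Phi_t(0,1;1,0)$ and
$G_t(\delta w,1)=\hat\Phi_t(1,\delta^2w;w,1)$ are holomorphic across $t=0$. Thus
both end-points converge, and
$$V(G_t)=O(|\delta|^{-1}).$$
On the other hand, $G_t(1,v)=\delta^{-1}v\,\kappa_t(v)$, where
$\kappa_t(v)=\hat\Phi_t(1,\delta/v;1,\delta v)$. By (\ref{hom}),
$$\oint_{|v|=1}\kappa_t^*\alpha=2\pi i\,\delta\, a(G_t).$$
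Near the node, $\hat\Phi_t(1,p_1;1,q_1)$ is the restriction of a holomorphic map
of $(t,p_1,q_1)$. So the loop $\kappa_t$ lies in a fixed coordinate ball and has
length $O(|\delta|)$. It bounds a disk of area $O(|\delta|^2)$, and by Stokes'
theorem the integral is $O(|\delta|^2)$. Hence $a(G_t)=O(|\delta|)$, and both $a$
and $aV$ are bounded.
\end{proof}

\section{Monodromy}

Fix $x\in Z-N$ and a point $\hat x\in\hZ$ over it. The conics with
$F(1,0)=\hat x$ form a quasi-projective variety. Let $F^0$ be one which
parametrizes the twistor fiber through $x$. By (\ref{split}), the variety is
smooth of dimension $2n+2$ at $F^0$, with tangent space
$H^0(TZ|_C\otimes\cO(-1))$. Let $\cH$ be its irreducible component through $F^0$.
It is preserved by the connected group of substitutions
$F\mapsto F(u+sv,\lambda v)$. Define
$$e:\cH\to\hZ,\qquad e(F)=F(0,1).$$
By (\ref{split}) again, $\varpi\circ e$ is a submersion at $F^0$. The
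substitution $v\mapsto\lambda v$ multiplies $e$ by $\lambda^2$ and $a$ by
$\lambda$. Thus $e$ is a dominant, equivariant map between varieties of equal
dimension, and there is a hypersurface $\Delta\subset Z$ such that $e$ is a
connected, finite, unramified covering over $\varpi^{-1}(Z-\Delta)$.

Through the local inverses of $e$, we regard $a$ as a multi-valued algebraic
function on $\hZ$, homogeneous of degree $\frac12$. Lemma \ref{var} says that
\begin{equation}\label{grad}
da=\tfrac12\,\omega(V,\cdot),\qquad d(a^2)=\omega(aV,\cdot).
\end{equation}
The branches of $a^2$ are local sections of $L$ over $Z-\Delta$. We enlarge
$\Delta$ so that distinct branches take distinct values at every point of
$Z-\Delta$.

\begin{prop}\label{single}
There is a global holomorphic section $\eta$ of $L$ with $a^2=\eta\circ e$.
\end{prop}

\begin{proof}
We first choose {\em test curves}, whose homology classes add up to $[C]$.

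Suppose that some broken conic consists of two free lines. By (F1) and Lemma
\ref{lines}, we can deform each line separately so that it misses $\Lambda_x$ and
is transverse to $\Delta$. These two lines are the test curves.

Suppose instead that there is no such broken conic, and consider any broken conic
$\ell_1\cup\ell_2$ with $x\in\ell_1$. Since $x\notin N$, the line $\ell_1$ is
free. So $\ell_2$ lies in $N$, and passes through a point of $\Lambda_x\cap N$.
No component of $\Lambda_x$ lies in $N$, since each contains $x$; hence
$\dim(\Lambda_x\cap N)\leq n-1$. By Lemma \ref{lines}, the broken conics through
$x$ therefore lie in a subvariety of dimension at most $(n-1)+n=\dim Z-2$. By
(F1), we can deform a twistor fiber so that it misses both this subvariety and
$\Lambda_x$, and is transverse to $\Delta$. This conic is the test curve.

Now let $\Gamma:\C^2-0\to\hZ$ be a test curve, of degree $k\in\{1,2\}$, and let
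$h$ be a branch of $a^{2/k}\circ\Gamma$. Then $h$ is algebraic and homogeneous of
degree $1$. Its two partial derivatives are thus algebraic functions on $\CP_1$,
holomorphic away from the finitely many points which map to $\Delta$. Approach
one of these points along an affine line in $\C^2-0$. After a finite base change,
each branch of $e^{-1}\circ\Gamma$ becomes a family as in Lemma \ref{bound}. That
lemma bounds $aV$ if $k=1$, and $V$ if $k=2$. In both cases (\ref{grad}) shows
that the partial derivatives of $h$ stay bounded. An algebraic function on
$\CP_1$ without poles is constant, so $h$ is linear. Hence every branch of
$a^2\circ\Gamma$ is a polynomial. Since branches are distinguished by their
values, $a^2$ has trivial monodromy around every loop in a test curve which
avoids $\Delta$.

By (F3), each irreducible component of $\Delta$ meets a test curve, and a small
loop in that curve around the intersection is a meridian of the component. As $Z$
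is simply connected, these meridians and their conjugates generate
$\pi_1(Z-\Delta)$. So $a^2$ has no monodromy at all. Since the covering $e$ is
connected, there is just one branch, and it is a rational section $\eta$ of $L$.
Finally, Lemma \ref{bound} shows that $\eta$ is bounded on any algebraic arc
which crosses $\Delta$ at a point outside $\Lambda_x$. As $\Lambda_x$ has
codimension at least $2$, the section $\eta$ has no poles.
\end{proof}

\begin{cor}\label{field}
For each $x\in Z-N$, there is a non-zero contact field which vanishes at $x$
together with its first derivatives.
\end{cor}

\begin{proof}
Let $X$ be the Hamiltonian field of $\eta$, and $\xi$ its projection to $Z$. By
(\ref{grad}), $X(F(0,1))=aF_u(0,1)$ for general $F\in\cH$, and hence for all
$F\in\cH$. Applying this to $F(u+sv,v)$ gives $X(F(s,1))=aF_u(s,1)$. In terms of
$w=1/s$ and $f(w)=\varpi F(1,w)$, this reads
$$\xi(f(w))=-a(F)\,w^2f'(w).$$
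Since $a(F^0)\neq 0$, the field $\xi$ is not zero. It vanishes at $x$, and its
derivative there kills every $f'(0)$. By (\ref{split}), the map $F\mapsto f'(0)$
is a submersion at $F^0$, so these vectors span $T_xZ$.
\end{proof}

\section{The Finiteness Theorem}

\begin{prop}\label{sym}
Suppose that a non-zero contact field vanishes at $J\in Z$ together with its
first derivatives. Then some isometry of $M$ fixes $m=\wp(J)$ and acts on $T_mM$
by $-1$.
\end{prop}

\begin{proof}
Write the field as $\tilde K_1+i\tilde K_2$, using Lemma \ref{kill}. Its
horizontal part at any $I\in Z$ is $K_1+IK_2$. Along $\wp^{-1}(m)$ this is a
section of $\cO(1)^{\oplus 2n}$ with a double zero, so it vanishes identically.
Taking $I=\pm J$, we get $K_1(m)=K_2(m)=0$. We may therefore write
$\nabla K_j|_m=A_j+B_j$, with $A_j\in\mathfrak{sp}(n)$ and $B_j\in Q_m$.
Differentiating the horizontal part along horizontal curves through $J$ gives
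$$A_1+B_1+JA_2+JB_2=0 .$$
Here $JA_2$ is symmetric, and $JB_2=c+B$ with $c\in\mathbb{R}$ and $B\in Q_m$.
The symmetric and skew parts of the equation give $A_2=cJ$ and $A_1=-B_1-B$.
Since $\mathfrak{sp}(n)\cap Q_m=0$, we conclude that $A_1=A_2=0$.

One of the $K_j$ is non-zero, and a Killing field is determined by its $1$-jet at
a point. For this $j$ we thus have $\nabla K_j|_m=rI$, with $r>0$ and $I^2=-1$.
The flow of $K_j$ at time $\pi/r$ has differential $\exp(\pi I)=-1$ at $m$.
\end{proof}

\begin{mainB}
Every positive quaternionic-K\"ahler manifold is a symmetric space.
\end{mainB}

\begin{proof}
Let $R$ be the curvature tensor. By Corollary \ref{field} and Proposition
\ref{sym}, $\nabla R$ is invariant under $-1$ at each point of the dense set
$\wp(Z-N)$. Having odd rank, it vanishes there, and so everywhere. As $M$ is
complete and simply connected, it is symmetric \cite[Chapter IV]{hel}.
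\end{proof}

\begin{mainA}
For each $n\geq 1$, the positive quaternionic-K\"ahler manifolds of dimension
$4n$ fall into finitely many classes under isometry and rescaling.
\end{mainA}

\begin{proof}
Rescale so that $\mathrm{Ric}=g$. By Theorem B, $M$ is a product of irreducible,
simply connected symmetric spaces of compact type, and the equation
$\mathrm{Ric}=g$ fixes the scale of each factor. Cartan's list
\cite[Chapter X]{hel} contains only finitely many such spaces of dimension at
most $4n$.
\end{proof}

\section{Other Results}

With Wolf's list \cite{wo,besse}, Theorem B makes the count explicit. Write
$M=\mathsf{G}/\mathsf{K}$ with $\mathsf{G}$ simply connected. Then
$\mathsf{K}=Sp(n)\times Sp(1)$ for $\mathbb{HP}_n$, and
$\mathsf{K}=S(U(n)\times U(2))$ for $Gr_2(\C^{n+2})$. The remaining spaces are the
real Grassmannians $\widetilde{Gr}_4(\mathbb{R}^{n+4})$ with $n\geq 3$, and five
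exceptional spaces with $n=2,7,10,16,28$. For these,
$\mathsf{K}=(\mathsf{H}\times Sp(1))/\mathbb{Z}_2$ with $\mathsf{H}$ simply
connected. There are thus at most four manifolds in any one dimension. Since
$\pi_2(M)=\pi_1(\mathsf{K})$, we also recover the second theorem of \cite{L}.

\begin{cor}[Strong Rigidity]
A positive quaternionic-K\"ahler $4n$-manifold is simply connected. Its second
homotopy group is $0$ if it is homothetic to $\mathbb{HP}_n$, is $\mathbb{Z}$ if
it is homothetic to $Gr_2(\C^{n+2})$, and is $\mathbb{Z}_2$ otherwise.
\end{cor}

\begin{thebibliography}{99}

\bibitem{besse} A. Besse, {\bf Einstein Manifolds}, Springer-Verlag, 1987.

\bibitem{fu} B. Fu, {\em The Classification of Fano Contact Manifolds Revisited},
arXiv:2611.01423.

\bibitem{fp} W. Fulton and R. Pandharipande, {\em Notes on Stable Maps and
Quantum Cohomology}, {\bf Proc.\ Sympos.\ Pure Math.\ 62}, Part 2 (1997) 45--96.

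\bibitem{hel} S. Helgason, {\bf Differential Geometry, Lie Groups, and Symmetric
Spaces}, Academic Press, 1978.

\bibitem{hlw} Z. Hu, K. Liu and X. Wan, {\em Transverse Rational Curves and the
LeBrun-Salamon Conjecture}, arXiv:2610.10410.

\bibitem{hlw2} Z. Hu, K. Liu and X. Wan, {\em Transverse Rational Curves and the
Homogeneity of Contact Fano Manifolds}, arXiv:2610.38736.

\bibitem{keb} S. Kebekus, {\em Lines on Contact Manifolds},
{\bf J. Reine Angew.\ Math.\ 539} (2001) 167--177.

\bibitem{kpsw} S. Kebekus, T. Peternell, A.J. Sommese and J.A. Wi\'sniewski,
{\em Projective Contact Manifolds}, {\bf Inv.\ Math.\ 142} (2000) 1--15.

\bibitem{ko} J. Koll\'ar, {\bf Rational Curves on Algebraic Varieties},
Springer-Verlag, 1996.

\bibitem{L} C. LeBrun, {\em A Finiteness Theorem for Quaternionic-K\"ahler
Manifolds with Positive Scalar Curvature}, arXiv:alg-geom/9302005.

\bibitem{ls} C. LeBrun and S. Salamon, {\em Strong Rigidity of Positive
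Quaternion-K\"ahler Manifolds}, {\bf Inv.\ Math.\ 118} (1994) 109--132.

\bibitem{nt} T. Nitta and M. Takeuchi, {\em Contact Structures on Twistor
Spaces}, {\bf J. Math.\ Soc.\ Japan 39} (1987) 139--162.

\bibitem{oai} OpenAI, {\em Contact Fano Manifolds and the LeBrun-Salamon
Conjecture}, preprint, 23 September 2026, github.com/openai/math.

\bibitem{S} S. Salamon, {\em Quaternionic K\"ahler Manifolds},
{\bf Inv.\ Math.\ 67} (1982) 143--171.

\bibitem{wis} J.A. Wi\'sniewski, {\em Lines and Conics on Fano Contact
Manifolds}, preprint, 2000.

\bibitem{wo} J.A. Wolf, {\em Complex Homogeneous Contact Manifolds and
Quaternionic Symmetric Spaces}, {\bf J. Math.\ Mech.\ 14} (1965) 1033--1047.

\bibitem{ye} Y.-G. Ye, {\em The Singular LeBrun Transform: Complex Conformal and
Contact Geometry}, arXiv:2611.21010.

\end{thebibliography}
\end{document}
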